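\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rl}{\operatorname{Re}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cR}{\mathcal R}
\newcommand{\bT}{\mathbf T}
\newcommand{\us}{\underline s}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\PP}{\mathbb P}

\title{Existence and uniqueness of Gauntlett--Kim metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

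\begin{document}

\begin{abstract}
We study the Gauntlett--Kim equation, a sixth-order equation for a K\"ahler
metric of positive scalar curvature. In complex dimensions three and four it
describes supersymmetric $AdS_3$ and $AdS_2$ backgrounds of supergravity. We
prove that, on a compact K\"ahler manifold of any dimension $n\geq3$, a K\"ahler
class contains a solution if and only if an explicit energy is coercive modulo
automorphisms. The solution is unique modulo automorphisms, and its existence
forces an algebro-geometric semistability condition. The a priori estimates rest
on a Bochner formula and on a Faber--Krahn inequality proved by transport along
geodesics in the space of K\"ahler metrics.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a compact connected K\"ahler manifold of complex dimension $n\geq3$.
The \emph{Gauntlett--Kim equation} for a K\"ahler form $\omega$ on $X$ is
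\begin{equation}\label{eq:GK}
2\Delta s=s^2-|\rho|^2,\qquad s>0.
\end{equation}
Here $\rho$ is the Ricci form, $s=\tr_\omega\rho$, and
$\Delta=\tr_\omega\ddb$. In Riemannian terms it reads
$\Box R=\frac12R^2-R_{ab}R^{ab}$, with $R>0$. We call its solutions
\emph{GK metrics}. Integration over $X$ gives the necessary conditions
\begin{equation}\label{eq:top}
c_1(X)\cdot[\omega]^{n-1}>0,\qquad c_1(X)^2\cdot[\omega]^{n-2}=0.
\end{equation}
Throughout, we fix a K\"ahler class $[\omega_0]$ satisfying \eqref{eq:top}.

For $n=3$, a GK metric gives a supersymmetric $AdS_3\times Y_7$ solution of type
IIB supergravity \cite{Kim}. For $n=4$, it gives an $AdS_2\times Y_9$ solution of
eleven-dimensional supergravity \cite{KP}. The geometry was formulated in all
dimensions by Gauntlett and Kim \cite{GK}. Couzens, Gauntlett, Martelli and
Sparks \cite{CGMS} showed how to compute the physical invariants of a solution
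from cohomological data, assuming that it exists. This leaves the problem of
deciding which K\"ahler classes contain a GK metric, and how many.

The closest earlier work is that of Apostolov, Lahdili and Lee \cite{ALL}. They
interpret \eqref{eq:GK} as a moment map equation, and obtain a Mabuchi
functional, obstructions of Futaki and Matsushima type, and a deformation
theorem. They also ask whether existence implies stability, and identify two
difficulties. The functional is not defined along weak geodesics, and it is
convex only where the scalar curvature stays positive. To our knowledge, all
known GK metrics are explicit or come from perturbation and gluing, most recently
in \cite{ALLR}.

To state our results, write $\omega_\vp=\omega_0+\ddb\vp$,
$\cH=\{\vp:\omega_\vp>0\}$, $\rho_0=\Ric(\omega_0)$ and
$F_\vp=\log(\omega_\vp^n/\omega_0^n)$. For $\vp\in\cH$ and
$f\in C^\infty(X,\mathbb R)$, put
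\begin{equation}\label{eq:K}
\cK(\vp,f)=\int_X\big(|\nabla f|_{\omega_\vp}^2+2f\tr_{\omega_\vp}\rho_0\big)\omega_\vp^n
-n\sum_{j=0}^{n-2}\int_X\vp\,\rho_0^2\wedge\omega_\vp^j\wedge\omega_0^{n-2-j}.
\end{equation}
Up to normalization, $\cK(\vp,F_\vp)$ is the functional of \cite{ALL}, which goes
back to the energy $E_1$ of Chen and Tian \cite{CT}. Let $G$ be the connected
group of automorphisms generated by the holomorphic vector fields with zeros, and
let $I$ be Aubin's functional.

\begin{definition}
A pair $(\vp,f)$ is \emph{admissible} if $f\geq F_\vp$. The energy $\cK$ is
\emph{coercive} if there are $\delta,C>0$ such that all admissible pairs satisfy
\[
\cK(\vp,f)\geq\delta\inf_{g\in G}I(g\cdot\vp)-C .
\]
\end{definition}

\begin{theorem}\label{th:main}
The class $[\omega_0]$ contains a GK metric if and only if $\cK$ is coercive. In
this case the GK metric is unique modulo $G$.
\end{theorem}

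This is the analogue for \eqref{eq:GK} of the theorems of Chen--Cheng \cite{CC},
Berman--Darvas--Lu \cite{BDL} and Berman--Berndtsson \cite{BB} on constant scalar
curvature. We do not assume that the class contains a metric of positive scalar
curvature. The main analytic step is the following estimate.

\begin{theorem}\label{th:compact}
For every $A$, the GK metrics $\omega_\vp$ with $I(\vp)\leq A$ form a compact set
of K\"ahler metrics in the $C^\infty$ topology.
\end{theorem}

We also obtain an obstruction in terms of intersection numbers. The terminology
is recalled in Section~\ref{sub:tc}.

\begin{theorem}\label{th:stab}
Suppose that $[\omega_0]$ contains a GK metric. Let $(\cX,\mathcal A)$ be a smooth
test configuration, and let $D$ be a real divisor supported on $\cX_0$ with
$D\geq K_{\cX/X\times\PP^1}+\cX_{0,\mathrm{red}}-\cX_0$. Then
\[
-\big(c_1(X)-D\big)^2\cdot\mathcal A^{n-1}\geq0 .
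\]
\end{theorem}

Our starting point is the treatment of gravitating vortices by
\'Alvarez-C\'onsul, Garcia-Fernandez, Garc\'{\i}a-Prada and Pingali \cite{AGGP}
(see \cite{AGGPY} for a correction). They regard a K\"ahler metric and a metric on
a line bundle as a single unknown. The monotonicity of the moment map along
geodesics of such pairs then gives stability, and its linearization gives
openness in a continuity method. We apply this idea to the anticanonical bundle,
with the metric $e^f\omega_0^n$. The equality $f=F_\vp$ is relaxed to the
inequality $f\geq F_\vp$, which survives along geodesics by the maximum
principle. Positivity of $s$ is then needed only at one endpoint, and both
difficulties raised in \cite{ALL} disappear. Approximate geodesics were combined
with a Bogomolov-type inequality by Pingali and Yao \cite{PY}, for the
K\"ahler--Yang--Mills equations.

The estimates of \cite{CC} do not apply directly, because $s$ is an unknown with
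no a priori bound. We replace them by a Bochner formula in which \eqref{eq:GK}
cancels the norm of the Ricci form (Lemma~\ref{lem:bochner}), and by a
Faber--Krahn inequality (Proposition~\ref{prop:FK}).

The criterion in Theorem~\ref{th:main} is analytic, and we do not prove a converse
to Theorem~\ref{th:stab}. We also do not treat orbifolds, irregular foliations, or
the additional harmonic form allowed in \cite{ALL}.

\section{The energy and the moment map}

\subsection{Notation and standard facts}

Norms and traces are taken with respect to $\omega=\omega_\vp$ unless indicated,
and $|\nabla u|^2=\tr(i\partial u\wedge\bar\partial u)$. We write $\nabla u$ for
the $(1,0)$-gradient and $\nabla\nabla u$ for the $(2,0)$-Hessian. For a real
$(1,1)$-form $\alpha$, we write $\alpha[u]$ for the associated Hermitian form
evaluated on $\nabla u$. Set
\[
Q(\alpha,\beta)=\tr\alpha\tr\beta-\langle\alpha,\beta\rangle,
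\quad\text{so that}\quad
Q(\alpha,\beta)\,\omega^n=n(n-1)\,\alpha\wedge\beta\wedge\omega^{n-2}.
\]
Let $V=\int\omega_0^n$, and let $\us>0$ be the average of $\tr\rho_0$. Recall that
\[
I(\vp,\psi)=\int(\vp-\psi)(\omega_\psi^n-\omega_\vp^n),\qquad
\cE(\vp)=\frac1{n+1}\sum_{j=0}^n\int\vp\,\omega_\vp^j\wedge\omega_0^{n-j},
\]
and $I(\vp)=I(\vp,0)$. In the following facts, potentials in $\cH$ are normalized
by $\sup=0$, except in (P4).

\begin{itemize}
\item[(P1)] We have $\int(-\vp)\omega_\vp^j\wedge\omega_0^{n-j}\leq C+I(\vp)$ and
$I(\vp)/(n+1)\leq-\cE(\vp)\leq C+I(\vp)$.
\item[(P2)] $I$ satisfies a triangle inequality up to a dimensional factor, and
$\int i\partial u\wedge\bar\partial u\wedge(\omega_0+\omega_\psi)^{n-1}\leq C(I(u)+I(\psi))$
\cite[\S1]{BBEGZ}. Integrating by parts and using Cauchy--Schwarz, we get
$\int(-u)\omega_\psi^j\wedge\omega_0^{n-j}\leq C_A(1+I(u))^{1/2}$ whenever
$I(\psi)\leq A$.
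\item[(P3)] If $I(\vp)\leq A$, then $\int e^{-p\vp}\omega_0^n\leq C_{A,p}$ for every
$p>0$ \cite[\S1]{BBEGZ}.
\item[(P4)] On $\{\cE=0\}$, the group $G$ preserves the Darvas distance $d_1$, and
$d_1(0,\cdot)$ is comparable to $I$ up to additive and multiplicative constants.
Weak geodesics are $d_1$-geodesics. In the completion, convergence in $d_1$ and in
$I$ agree \cite{Da,DR}. Sets on which the entropy $\int F_\vp\omega_\vp^n$ is
bounded are relatively compact there \cite[Theorem~2.17]{BBEGZ}.
\item[(P5)] A bound for $e^{F_\vp}$ in $L^p(\omega_0^n)$, with $p>1$, gives a bound
for $\|\vp\|_{C^0}$ \cite{Ko}.
\end{itemize}

\subsection{Variations of the energy}

Let $\rho_f=\rho_0-\ddb f$. Differentiating \eqref{eq:K} and integrating by parts
gives
\begin{equation}\label{eq:dK}
d\cK(\dot\vp,\dot f)=\int\big(2\dot f\tr\rho_f-\dot\vp\,Q(\rho_f,\rho_f)\big)\omega^n .
\end{equation}
By \eqref{eq:top}, $\cK$ is unchanged when a constant is added to $\vp$. Moreover,
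\begin{equation}\label{eq:quad}
\cK(\vp,f+w)=\cK(\vp,f)+\int\big(2w\tr\rho_f+|\nabla w|^2\big)\omega^n .
\end{equation}

The one-form \eqref{eq:dK} depends only on the pair $(\omega_\vp,e^f\omega_0^n)$.
Hence coercivity does not depend on the choice of $\omega_0$ in its class. The
group $G$ acts on such pairs by pull-back. This action preserves admissibility and
changes $\cK$ by a character. In particular, \emph{if $\cK$ is bounded below on
admissible pairs, then it is $G$-invariant}.

Let $\zeta$ be a complex coordinate, with $\operatorname{Im}\zeta$ taken modulo
$2\pi$. Put $\tau=\zeta+\bar\zeta$ and $\varpi=i\,d\zeta\wedge d\bar\zeta$. A path
$(\vp_\tau,f_\tau)$ defines functions $\Phi$ and $f$ on the product of $X$ with an
annulus, and forms $\Omega=\omega_0+\ddb\Phi$ and $R=\rho_0-\ddb f$ on this
product. The vector $\xi=\partial_\zeta-\nabla\dot\vp$ is $\Omega$-orthogonal to
$X$, and
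\[
c:=\Omega(\xi,\bar\xi)=\ddot\vp-|\nabla\dot\vp|^2 .
\]
Differentiating \eqref{eq:dK} gives the usual fibre integral formula
\begin{equation}\label{eq:d2K}
\frac{d^2\cK}{d\tau^2}\,\varpi=-n\int_XR^2\wedge\Omega^{n-1}.
\end{equation}
Similarly, $\cE''=\int c\,\omega^n$. For a K\"ahler form $\chi$, let $\cE^\chi$ be
the functional with differential $n\int\dot\vp\,\chi\wedge\omega^{n-1}$. Then
\begin{equation}\label{eq:Echi}
(\cE^\chi)''=\int\big(|\nabla\dot\vp|_\chi^2+c\tr\chi\big)\omega^n .
\end{equation}

\subsection{A family of moment map equations}

Fix a smooth positive volume form $\mu$ of mass $V$, and put
$\bar\vp=V^{-1}\int\vp\,\mu$. Then $\bar\vp\geq\sup\vp-C_0$ for a fixed $C_0$. For
$\lambda\geq0$, define
\[
f_\lambda(\vp)=F_\vp+\lambda(\bar\vp-\vp),\qquad
\cK_\lambda(\vp)=\cK(\vp,f_\lambda(\vp)).
\]
For $f=f_\lambda(\vp)$ we have $\rho_f=\Ric(\omega)+\lambda(\omega-\omega_0)$, and
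we write $s=\tr\rho_f$. By \eqref{eq:dK},
$d\cK_\lambda(\psi)=\int\psi\,\bT_\lambda(\vp)\,\omega^n$, where
\begin{equation}\label{eq:T}
\bT_\lambda(\vp)=2\Delta s-Q(\rho_f,\rho_f)-2\lambda s+2\lambda\us\,\mu/\omega^n .
\end{equation}
A \emph{$\lambda$-solution} is a potential with $\bT_\lambda(\vp)=0$ and $s>0$. The
$0$-solutions are the GK metrics. For $\lambda=0$, the next lemma is the
positivity found in \cite{ALL}.

\begin{lemma}\label{lem:hess}
At a $\lambda$-solution, the linearization $\mathbf L$ of $\bT_\lambda$ is a
self-adjoint elliptic operator of order six, and
\[
\int\psi\,\mathbf L\psi\,\omega^n\geq
2\int s\big(|\nabla\nabla\psi|^2+\lambda\,\omega_0[\psi]\big)\omega^n .
\]
\end{lemma}

\begin{proof}
The operator $\mathbf L$ is the Hessian of $\cK_\lambda$ at a critical point, and
its principal part is $-2\Delta^3$. Take a path with $\dot\vp=\psi$ and $c=0$ at
$\tau=0$, and let $f_\tau=f_\lambda(\vp_\tau)$. At $\tau=0$, \eqref{eq:d2K} becomes
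\[
\cK_\lambda''=2\int\big(|\iota_\xi R|_X^2-s\,R(\xi,\bar\xi)\big)\omega^n,
\]
where the first term is the squared norm of the restriction of $\iota_\xi R$ to
$X$. We have $\dot F=\Delta\psi$ and $\ddot F=\Delta|\nabla\psi|^2-|\ddb\psi|^2$.
Bochner's formula then gives
\[
(\rho_0-\ddb F)(\xi,\bar\xi)=-\ddot F+2\Rl\langle\nabla\dot F,\nabla\psi\rangle
+\Ric(\omega)[\psi]=-|\nabla\nabla\psi|^2 .
\]
Hence $-R(\xi,\bar\xi)=|\nabla\nabla\psi|^2+\lambda\omega_0[\psi]
+\lambda V^{-1}\int|\nabla\psi|^2\mu$.
\end{proof}

\section{Convexity along approximate geodesics}

We use the following theorem of Chen \cite{Ch}. Given $\vp_0,\vp_1\in\cH$ and a
small $\ve>0$, there is a smooth path $\vp_\tau$, $0\leq\tau\leq1$, joining them,
such that
\[
\Omega>0,\qquad\Omega^{n+1}=(n+1)\,\ve\,\omega_0^n\wedge\varpi .
\]
The functions $\vp_\tau$ and $\tr_{\omega_0}\omega_{\vp_\tau}$ are bounded
independently of $\ve$. As $\ve\to0$, the path converges uniformly to the weak
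geodesic. We call it the \emph{$\ve$-geodesic}.

Along it, $c=\ve e^{-F}$, where $F=F_{\vp_\tau}$. Thus $\vp_\tau$ is convex in
$\tau$ and $\cE''=\ve V$. Also $\Delta_\Omega\tau=0$ and
$\Delta_\Omega\tau^2=2e^F/\ve$. Since $e^F=\ve|d\zeta|^2_\Omega$ and
$\Ric(\Omega)=\rho_0$, Bochner's inequality for the holomorphic form $d\zeta$ gives
\begin{equation}\label{eq:subF}
\Delta_\Omega F\geq\rho_0(\xi,\bar\xi)/c=\tr_\Omega\rho_0-\tr_{\omega_{\vp_\tau}}\rho_0 .
\end{equation}
A similar use of this inequality appears in \cite{CLP}.

\begin{proposition}\label{prop:convex}
Let $\vp_0,\vp_1\in\cH$, $f_0=f_\lambda(\vp_0)$ and $f_1\geq f_\lambda(\vp_1)$. Let
$\vp_\tau$ be the $\ve$-geodesic, and let $f$ solve the linear Dirichlet problem
$\tr_\Omega R=0$ with boundary values $f_0,f_1$. For small $\ve$, the following
hold.
\begin{enumerate}
\item The function $\tau\mapsto\cK(\vp_\tau,f_\tau)$ is convex.
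\item $f_\tau\geq f_\lambda(\vp_\tau)-\sqrt\ve\,\tau(1-\tau)$.
\item If $s>0$ at $\vp_0$, then the derivative of $\cK(\vp_\tau,f_\tau)$ at
$\tau=0$ is at least
$\int\dot\vp_0\,\bT_\lambda(\vp_0)\,\omega_{\vp_0}^n-2\us V\sqrt\ve$.
\end{enumerate}
\end{proposition}

\begin{proof}
By uniqueness, $f$ does not depend on $\operatorname{Im}\zeta$. The form $R$ is
primitive, so $R^2\wedge\Omega^{n-1}\leq0$. Hence (1) follows from \eqref{eq:d2K}.

For (2), we allow constants to depend on the endpoints, but not on $\ve$. By the
arithmetic-geometric mean inequality, $\tr_\Omega(\omega_0+2\varpi)\geq2(n+1)$ for
small $\ve$. Therefore $\Delta_\Omega(\Phi-\tau^2)\leq-\frac12\tr_\Omega\omega_0$.
Since $|\Delta_\Omega f|\leq C\tr_\Omega\omega_0$, this barrier gives $f\geq-C$.

The function $u=f_\lambda(\vp_\tau)-f-\sqrt\ve\,\tau(1-\tau)$ is non-positive on
the boundary. Suppose that it has a positive interior maximum. At that point
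$F\geq-C$. Chen's bound then gives $\tr_{\omega_{\vp_\tau}}\omega_0\leq C$ there.
Now $\Delta_\Omega\Phi\leq n+1$, and $\bar\vp_\tau$ is convex in $\tau$. So
\eqref{eq:subF} gives, at the same point,
\[
\Delta_\Omega u\geq-C+2e^{-C}/\sqrt\ve>0,
\]
which is a contradiction.

Equality holds in (2) at $\tau=0$, so
$\dot f_0\geq\frac d{d\tau}f_\lambda(\vp_\tau)|_{\tau=0}-\sqrt\ve$. Inserting this
in \eqref{eq:dK} and using $s>0$ gives (3).
\end{proof}

Letting $\ve\to0$, we obtain the following.

\begin{corollary}\label{cor:min}
If $\vp$ is a $\lambda$-solution, then $\cK(\psi,f)\geq\cK_\lambda(\vp)$ for all
$\psi\in\cH$ and $f\geq f_\lambda(\psi)$.
\end{corollary}

The same convexity bounds the Dirichlet energy and the entropy.

\begin{lemma}\label{lem:lower}
For all $\vp\in\cH$ and all $f$,
\[
\cK(\vp,f)\geq\frac12\int|\nabla f|^2\omega^n+2\us\int f\omega^n-C(1+I(\vp)).
\]
\end{lemma}

\begin{proof}
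Normalize $\sup\vp=0$. Choose $g_0$ such that
$\beta=\rho_0-\frac{\us}n\omega_0-\ddb g_0$ is $\omega_0$-primitive. Let
$\widetilde\cK$ be given by \eqref{eq:K} with $\beta$ in place of $\rho_0$.
Formulae \eqref{eq:dK} and \eqref{eq:d2K} hold for $\widetilde\cK$.

Given a function $g$, join $(0,0)$ to $(\vp,g)$ by the $\ve$-geodesic and the
solution of $\tr_\Omega(\beta-\ddb g)=0$. As above, $\widetilde\cK$ is convex along
this path. Since $\dot\vp_0\leq\vp\leq0$, we get
\[
\widetilde\cK(\vp,g)\geq\int\dot\vp_0|\beta|^2_{\omega_0}\omega_0^n
\geq C\int\dot\vp_0\,\omega_0^n=C\big(\cE(\vp)-\ve V/2\big).
\]
By (P1), $\int(|\nabla g|^2+2g\tr\beta)\omega^n\geq-C(1+I(\vp))$ for every $g$.
Rescaling $g$ yields
\[
\Big|\int g\tr\beta\,\omega^n\Big|\leq C(1+I(\vp))^{1/2}\|\nabla g\|_{L^2(\omega)} .
\]
We have $\tr\rho_0-\us=\tr\beta+\Delta(g_0-\us\vp/n)$, and
$\|\nabla(g_0-\us\vp/n)\|^2_{L^2(\omega)}\leq C(1+I(\vp))$. So the same bound holds
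with $\tr\rho_0-\us$ in place of $\tr\beta$. The lemma follows from \eqref{eq:K}
and (P1).
\end{proof}

\section{From GK metrics to stability}

In this section $\omega_{\vp_*}$ is a GK metric and $\cK_*=\cK_0(\vp_*)$. By
Corollary~\ref{cor:min}, $\cK\geq\cK_*$ on admissible pairs. Hence $\cK$ is
$G$-invariant.

\subsection{Uniqueness and coercivity}

We adapt the perturbation argument of \cite{BB,BDL} and the existence-properness
principle of \cite{DR}. For $\psi\in\cH$, let $J_\psi$ be the functional
$\cE^{\omega_\psi}-n\cE$, normalized by $J_\psi(\psi)=0$. It satisfies
\[
I(\psi,\vp)/(n+1)\leq J_\psi(\vp)\leq I(\psi,\vp).
\]
By \eqref{eq:Echi}, $J_\psi''\geq-n\ve V$ along $\ve$-geodesics.

\begin{lemma}\label{lem:rigid}
For every $\psi\in\cH$ there is $g\in G$ with the following property. If
$(\vp_j,f_j)$ are admissible, $I(\vp_j)$ is bounded and $\cK(\vp_j,f_j)\to\cK_*$,
then
\[
\liminf_jJ_\psi(\vp_j)\geq J_\psi(g\cdot\vp_*).
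\]
\end{lemma}

\begin{proof}
Let $K$ be the identity component of the group of Hamiltonian isometries of
$\omega_{\vp_*}$, and let $K^{\mathbb C}\subset G$ be its complexification. By the
polar decomposition, the orbit $K^{\mathbb C}\cdot\vp_*$ is a union of smooth
geodesic rays generated by Killing potentials. The functional $J_\psi$ is convex
on these rays and tends to infinity on each non-constant one. So it attains a
minimum on the orbit (see \cite[\S4]{BB}).

Replace $\vp_*$ by a minimizer $g\cdot\vp_*$, which is again a GK metric. Write
$dJ_\psi(\dot\vp)=\int\dot\vp\,\mathbf j(\vp)\,\omega^n$. Then $\mathbf j(\vp_*)$
is orthogonal to the Killing potentials of $\omega_{\vp_*}$. By
Lemma~\ref{lem:hess}, we can solve $\mathbf Lw=-\mathbf j(\vp_*)$. For small
$\eta>0$, the potential $\vp^\eta=\vp_*+\eta w$ has $s>0$ and satisfies
\[
\bT_0(\vp^\eta)+\eta\,\mathbf j(\vp^\eta)=O(\eta^2).
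\]

Normalize $\sup(\vp_j-\vp^\eta)=0$, and join $\vp^\eta$ to $\vp_j$ by the
$\ve$-geodesic. Its initial velocity is non-positive. The $L^1$ norm of this
velocity is therefore $\cE(\vp^\eta)-\cE(\vp_j)+\ve V/2$, which is bounded
independently of $j$ and $\eta$. Applying Proposition~\ref{prop:convex} and letting
$\ve\to0$, we obtain
\[
\cK(\vp_j,f_j)+\eta J_\psi(\vp_j)\geq\cK_0(\vp^\eta)+\eta J_\psi(\vp^\eta)-C\eta^2
\geq\cK_*+\eta J_\psi(\vp^\eta)-C\eta^2 .
\]
Let $j\to\infty$, divide by $\eta$, and let $\eta\to0$.
\end{proof}

\begin{proof}[Proof of uniqueness in Theorem~\ref{th:main}]
Let $\omega_\psi$ be another GK metric. By Corollary~\ref{cor:min},
$\cK_0(\psi)=\cK_*$. Apply Lemma~\ref{lem:rigid} to the constant sequence
$(\psi,F_\psi)$. It gives $J_\psi(g\cdot\vp_*)=0$, that is,
$\omega_\psi=g^*\omega_{\vp_*}$.
\end{proof}

\begin{proof}[Proof of necessity in Theorem~\ref{th:main}]
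Normalize all potentials by $\cE=0$, and suppose that $\cK$ is not coercive. By
(P4) and $G$-invariance, there are admissible pairs $(\vp_j,f_j)$ for which
$d_j=d_1(\vp_*,\vp_j)$ satisfies
\[
d_j\to\infty,\qquad \cK(\vp_j,f_j)/d_j\to0,\qquad
d_j\leq\inf_{g\in G}d_1(g\cdot\vp_*,\vp_j)+1/j .
\]
Apply Proposition~\ref{prop:convex} with endpoints $\vp_*,\vp_j$ and with $\ve$
sufficiently small, depending on $j$. Evaluate at $\tau=1/d_j$ and add $\sqrt\ve$
to $f_\tau$. This gives admissible pairs $(u_j,f_j')$ with
$\cK(u_j,f_j')\to\cK_*$ and $d_1(\vp_*,u_j)\to1$. By the triangle inequality,
\begin{equation}\label{eq:far}
\inf_{g\in G}d_1(g\cdot\vp_*,u_j)\geq1-o(1).
\end{equation}

By Lemma~\ref{lem:lower}, the entropy of $u_j$ is bounded. So, after passing to a
subsequence, $u_j$ converges in $d_1$ to some $u$. Lemma~\ref{lem:rigid} with
$\psi=u_k$ gives $g_k\in G$ such that
\[
I(u_k,g_k\cdot\vp_*)\leq(n+1)\liminf_jI(u_k,u_j).
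\]
The right-hand side tends to zero as $k\to\infty$. By (P2) and (P4),
$g_k\cdot\vp_*\to u$ in $d_1$. This contradicts \eqref{eq:far}.
\end{proof}

\subsection{Test configurations}\label{sub:tc}

By a \emph{smooth test configuration} $(\cX,\mathcal A)$ we mean the following
data. First, $\cX$ is a compact manifold with a $\mathbb C^*$-action and an
equivariant bimeromorphic morphism $\cX\to X\times\PP^1$. This morphism is an
isomorphism away from the fibre $\cX_0$ over $0$, and $\cX_0$ has simple normal
crossing support. Second, $\mathcal A$ is a K\"ahler class on $\cX$ that differs
from the pull-back of $[\omega_0]$ by a real divisor supported on $\cX_0$.

\begin{proof}[Proof of Theorem~\ref{th:stab}]
Choose an $S^1$-invariant K\"ahler form $\Omega\in\mathcal A$, and write
$\Omega=\omega_0+\ddb\Phi$ outside $\cX_0$. Let $f=-\log|\sigma_D|^2$, where
$\sigma_D$ is the canonical section of $D$ and the norm is smooth and invariant.
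Then $R=\rho_0-\ddb f$ extends smoothly to $\cX$ and represents
$2\pi(c_1(X)-D)$. Let $z=e^{-\zeta}$ be the coordinate on $\PP^1$. Near $\cX_0$,
\[
\Omega^n\wedge\varpi\leq\frac{C\,\Omega^{n+1}}{|\sigma_{\cX_{0,\mathrm{red}}}|^2},
\qquad
\omega_0^n\wedge\varpi\geq
\frac{|\sigma_{K_{\cX/X\times\PP^1}}|^2\,\Omega^{n+1}}{C\,|\sigma_{\cX_0}|^2}.
\]
By the hypothesis on $D$, we have $F_{\vp_\tau}\leq f_\tau+C$ for $\tau\geq0$.
Hence $\cK(\vp_\tau,f_\tau)$ is bounded below as $\tau\to+\infty$. Its derivative
tends to $0$ as $\tau\to-\infty$, because $\Phi$ and $f$ are smooth near the fibre
at infinity. By \eqref{eq:d2K}, its derivative tends to
$-\frac n{2\pi}\int_\cX R^2\wedge\Omega^{n-1}$ as $\tau\to+\infty$. This number is
therefore non-negative.
\end{proof}

\section{A priori estimates}

The aim of this section is the following result, which does not assume coercivity.

\begin{theorem}\label{th:est}
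Fix $A,\Lambda>0$. The $\lambda$-solutions with $0\leq\lambda\leq\Lambda$,
$\sup\vp=0$ and $I(\vp)\leq A$ are bounded in every $C^j$ norm, and they satisfy
$\omega_\vp\geq C^{-1}\omega_0$.
\end{theorem}

Let $\vp$ be such a solution, and let $f=f_\lambda(\vp)$. Constants depend only on
$X,\omega_0,\mu,A,\Lambda$.

\subsection{A Bochner formula}

Fix $k\geq1$ so large that $\theta=k\omega_0+\frac12\rho_0$ is K\"ahler, with
bisectional curvature at most $1/n$. Define
\begin{gather*}
\ell=\tfrac12f-k\vp,\qquad r=\tfrac12\rho_f,\qquad
\varrho=\lambda\us\,\mu/(2\omega^n),\\
x=|\nabla\ell|^2,\qquad t=\tr\theta,\qquad q=\tr r>0,\qquad W=x+t+q .
\end{gather*}
Then
\begin{gather}
H:=\ddb\ell=\theta-r-k\omega,\qquad
\Ric(\omega)=2r+\lambda(\omega_0-\omega),\label{eq:H}\\
\Delta q=q^2-|r|^2+\lambda q-\varrho,\label{eq:q}
\end{gather}
where \eqref{eq:q} is the equation $\bT_\lambda(\vp)=0$. Let $\Xi$ be the
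differential of the identity map $(X,\omega)\to(X,\theta)$, so that $|\Xi|^2=t$.
Put
\[
N=\nabla\Xi+\partial\ell\otimes\Xi+\Xi\otimes\partial\ell,\qquad T=\theta[\ell].
\]
Since $\nabla\Xi$ is symmetric and $\Xi$ is holomorphic,
\begin{equation}\label{eq:N}
\begin{split}
|N|^2&=|\nabla\Xi|^2+4\Rl\langle\nabla t,\nabla\ell\rangle+2xt+2T,\\
\Rl\langle N,\partial\ell\otimes\Xi\rangle&=\Rl\langle\nabla t,\nabla\ell\rangle+xt+T .
\end{split}
\end{equation}
The weight $e^{F/2}$ in the next lemma also occurs in the gradient estimate of
\cite{CC}.

\begin{lemma}\label{lem:bochner}
We have
\[
e^{-\ell}\Delta(e^\ell W)\geq
|\nabla\nabla\ell+\partial\ell\otimes\partial\ell|^2+|N|^2+t^2-CW-\varrho .
\]
\end{lemma}

\begin{proof}
The left-hand side is
$\Delta W+2\Rl\langle\nabla W,\nabla\ell\rangle+W(x+\Delta\ell)$, and
$\Delta\ell=t-q-kn$. The formulae of Bochner and Chern--Lu give
\begin{align*}
\Delta x&=|\nabla\nabla\ell|^2+|H|^2+\Ric(\omega)[\ell]
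+2\Rl\langle\nabla t-\nabla q,\nabla\ell\rangle,\\
\Delta t&\geq|\nabla\Xi|^2+\langle\Ric(\omega),\theta\rangle-t^2/n .
\end{align*}
We also have
\begin{align*}
\Rl\langle\nabla W,\nabla\ell\rangle&=\Rl\nabla\nabla\ell(\nabla\ell,\nabla\ell)+H[\ell]
+\Rl\langle\nabla t+\nabla q,\nabla\ell\rangle,\\
W(x+\Delta\ell)&=(x+t)^2-q^2-knW .
\end{align*}
Add these to \eqref{eq:q}. The terms in $\nabla q$ and in $q^2$ cancel. By
\eqref{eq:H},
\begin{align*}
\Ric(\omega)[\ell]+2H[\ell]&=2T+\lambda\omega_0[\ell]-(2k+\lambda)x,\\
|H|^2-|r|^2+\langle\Ric(\omega),\theta\rangle
&=|\theta|^2+\lambda\langle\omega_0,\theta\rangle-(2k+\lambda)t+2kq+k^2n .
\end{align*}
Now use $|\theta|^2\geq t^2/n$ and the first identity in \eqref{eq:N}, and complete
the square in $\nabla\nabla\ell$.
\end{proof}

Next we integrate against a slightly smaller power of $e^\ell$. Put
\[
\kappa=\tfrac18,\qquad a=1-\kappa,\qquad d\nu=e^{a\ell}\omega^n,\qquad Z=\int d\nu .
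\]
Since $|\bar\vp|\leq C$, we have
\begin{equation}\label{eq:ell}
\ell=\tfrac12F_\vp-(k+\tfrac\lambda2)\vp+O(1).
\end{equation}
By Cauchy--Schwarz and (P3), it follows that
\begin{equation}\label{eq:eell}
\int e^\ell\omega_0^n\leq C,\qquad\text{and hence}\qquad\int\varrho\,d\nu\leq C .
\end{equation}

\begin{lemma}\label{lem:integral}
We have $\int W\,d\nu\leq C(Z+1)$.
\end{lemma}

\begin{proof}
In this proof all integrals are with respect to $d\nu$. We write $\simeq$ and
$\lesssim$ for equality and inequality up to a bounded multiple of
$\cR=\int(1+W+\varrho)$. Put $P=-H[\ell]$. For any function $g$, integration by
parts gives
\begin{equation}\label{eq:ibp}
\int\Rl\langle\nabla g,\nabla\ell\rangle=\int g\,(q-t-ax+kn).
\end{equation}
Taking $g=x$, and then $g=t$ together with \eqref{eq:N}, we find
\begin{align}
\int\Rl(\nabla\nabla\ell+a\,\partial\ell\otimes\partial\ell)(\nabla\ell,\nabla\ell)
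&\simeq\int\big(x(q-t)+P\big),\label{eq:i1}\\
\int T&\simeq\int\big(\Rl\langle N,\partial\ell\otimes\Xi\rangle+t^2-qt-\kappa xt\big).
\label{eq:i2}
\end{align}

We compute $\int P$ by using \eqref{eq:q} a second time. By \eqref{eq:ibp} with
$g=q$,
\[
\int\Delta q\simeq a\int q(t-q+ax).
\]
On the other hand, let $r'=\theta-H=r+k\omega$. Then
\[
\int\Delta q\simeq\int Q(r',r')=\int\big(Q(\theta,\theta)-Q(H,\theta+r')\big).
\]
For a closed real $(1,1)$-form $\gamma$, Stokes' theorem gives
$\int Q(H,\gamma)=-a\int(x\tr\gamma-\gamma[\ell])$. Therefore
\[
\int\Delta q\simeq\int\big(Q(\theta,\theta)+ax(t+q)-2aT-aP\big).
\]
Since $Q(\theta,\theta)\geq0$, comparing the two expressions yields
\begin{equation}\label{eq:i3}
\int\big(xt+\kappa xq-2T+q^2-qt\big)\lesssim\int P .
\end{equation}
Pointwise, we have
\[
|\nabla\nabla\ell+\partial\ell\otimes\partial\ell|^2\geq\kappa^2x^2
+2\kappa\Rl(\nabla\nabla\ell+a\,\partial\ell\otimes\partial\ell)(\nabla\ell,\nabla\ell).
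\]
So \eqref{eq:i1} and \eqref{eq:i3} imply
\begin{equation}\label{eq:i4}
\int\Big(\kappa^2x^2+2\kappa\big((1+\kappa)xq-2T+q^2-qt\big)\Big)
\lesssim\int|\nabla\nabla\ell+\partial\ell\otimes\partial\ell|^2 .
\end{equation}

Now integrate Lemma~\ref{lem:bochner}. Moving the Laplacian onto
$e^{-\kappa\ell}$, the left-hand side gives
\[
\int W(\kappa^2x-\kappa\Delta\ell)\simeq
\kappa\int\big(\kappa x^2+(1+\kappa)xq-axt+q^2-t^2\big).
\]
Combining this with \eqref{eq:i4}, we obtain
\[
\int\Big(|N|^2+t^2+\kappa(1+\kappa)xq+\kappa axt+\kappa(q-t)^2\Big)\lesssim4\kappa\int T .
\]
By \eqref{eq:i2}, $4\kappa\int T\lesssim\int(|N|^2+4\kappa^2xt+4\kappa t^2)$. Since
$q>0$, $4\kappa\leq a$ and $4\kappa=\frac12$, we conclude that
$\int(q^2+t^2)\leq C\cR$.

Finally, \eqref{eq:ibp} with $g=1$ gives $a\int x=\int(q-t+kn)$. Hence
$\cR\leq C\int(1+q+t+\varrho)$. Young's inequality now gives
$\cR\leq C\int(1+\varrho)$, and the lemma follows from \eqref{eq:eell}.
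\end{proof}

\subsection{A Faber--Krahn inequality}

Lemma~\ref{lem:integral} says that $\ell$ varies slowly on the region that carries
$\nu$. The next result shows that such a region cannot have tiny volume with
respect to $\omega_0^n$. It does not involve \eqref{eq:GK}. The proof is in the
spirit of the transport proofs of logarithmic Sobolev inequalities \cite{OV}. For
density bounds along geodesics, compare \cite{DL}.

\begin{proposition}\label{prop:FK}
There is a constant $C=C(X,\omega_0)$ with the following property. Let $u\in\cH$
with $u\leq0$, and let $g,h\colon X\to[0,1]$ be smooth. Suppose that $h=1$ and
$u\geq-b$ on the support of $g$, where $b\geq0$. Suppose also that
$m=\int g\,\omega_0^n\in(0,1)$, and put $L=\frac12\log(1/m)$. Then, for
$0<S\leq L/2$,
\[
m\leq Ce^{-S}\int h\,\omega_0^n+\frac{C(1+b)S}{L}\int|\nabla h|^2_{\omega_u}\,\omega_0^n .
\]
\end{proposition}

\begin{proof}
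Put $D=e^L$ and $\eta=Dm=m^{1/2}$. Fix $B\geq1$ with $\rho_0+B\omega_0\geq0$. By
the theorem of Aubin and Yau \cite{Yau}, there is $\psi\in\cH$ such that
\[
\omega_\psi^n=e^{B\psi}(1+Dg)\,\omega_0^n .
\]
The maximum principle gives $\psi\leq0$, and integration gives $\sup\psi\geq-C$.
Since $\int(Dg)^2\omega_0^n\leq1$, (P5) yields $\psi\geq-C$. Integration also gives
$\int(1-e^{B\psi})\omega_0^n\leq\eta$. Hence $\int(-\psi)\omega_0^n\leq C\eta$ and
$\int(-\psi)\omega_\psi^n\leq C\eta$. The integrals
$\int(-\psi)\omega_\psi^j\wedge\omega_0^{n-j}$ increase with $j$, so they are all at
most $C\eta$.

Let $\psi_\tau$ be the $\ve$-geodesic from $\psi_0=\psi$ to $\psi_1=0$. By convexity
in $\tau$ and the comparison principle,
\begin{equation}\label{eq:barrier}
\psi-C\ve\,\tau(1-\tau)\leq\psi_\tau\leq0 .
\end{equation}

\emph{Step 1: the density.} We claim that, for small $\ve$,
\begin{equation}\label{eq:density}
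\omega_{\psi_\tau}^n\leq CD^{1-\tau}\omega_0^n .
\end{equation}
The function $F_{\psi_\tau}-B\psi_\tau-(1-\tau)\log(1+D)-\tau(1-\tau)$ is
non-positive on the boundary. At a positive interior maximum we would have
$F_{\psi_\tau}\geq-C$. By \eqref{eq:subF}, its $\Omega$-Laplacian there would be at
least $-B(n+1)+2e^{-C}/\ve>0$. This is impossible, and \eqref{eq:density} follows.

\emph{Step 2: the kinetic energy.} Let $v_\tau$ be the gradient of $\dot\psi_\tau$
with respect to $\omega_{\psi_\tau}$, and let $E(\tau)=\cE^{\omega_u}(\psi_\tau)$.
By \eqref{eq:Echi}, $E''\geq\int|v_\tau|^2_{\omega_u}\omega_{\psi_\tau}^n$. By
\eqref{eq:barrier}, $E'(0)\geq-C\ve$. Integrating by parts,
\[
E(1)-E(0)=\sum_{j=0}^{n-1}\int(-\psi)\,\omega_\psi^j\wedge\omega_0^{n-j}
+\int u\,(1-e^{B\psi})\,\omega_0^n+\int(-u)e^{B\psi}Dg\,\omega_0^n .
\]
The second term is non-positive, and the third is at most $b\eta$. Thus
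$E(1)-E(0)\leq C(1+b)\eta$. By convexity of $E$, for small $\ve$,
\begin{equation}\label{eq:kinetic}
\int_0^{1/2}\!\!\int|v_\tau|^2_{\omega_u}\,\omega_{\psi_\tau}^n\,d\tau
\leq E'(\tfrac12)-E'(0)\leq C(1+b)\eta .
\end{equation}

\emph{Step 3: transport.} Let $M(\tau)=\int h\,\omega_{\psi_\tau}^n$. Then
$M(0)\geq\eta/C$. By \eqref{eq:density}, $M(S/L)\leq Ce^{-S}D\int h\,\omega_0^n$.
Moreover, $M'=-\Rl\int\partial h(v_\tau)\,\omega_{\psi_\tau}^n$. By Cauchy--Schwarz,
\eqref{eq:density} and \eqref{eq:kinetic},
\[
M(0)-M(S/L)\leq
C\Big((1+b)\,\eta\,\frac SL\,D\int|\nabla h|^2_{\omega_u}\omega_0^n\Big)^{1/2}.
\]
Divide by $D$, recall that $\eta=Dm$, and apply Young's inequality.
\end{proof}

\subsection{Bounds for the volume form and higher regularity}

\begin{lemma}\label{lem:Z}
We have $Z\leq C$.
\end{lemma}

\begin{proof}
Choose smooth functions $\chi_1,\chi_2\colon\mathbb R\to[0,1]$ as follows. The
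function $\chi_1$ equals $1$ on $[-\frac12,\frac12]$ and is supported in $[-1,1]$.
The function $\chi_2$ equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. For
integers $i,j\geq0$, put
\[
g_{ij}=\chi_1(\ell-i)\chi_1(\vp+j),\qquad h_{ij}=\chi_2(\ell-i)\chi_2(\vp+j),
\qquad m_{ij}=\int g_{ij}\,\omega_0^n .
\]
By \eqref{eq:eell} and (P3), $m_{ij}\leq Ce^{-i}$, and $m_{ij}\leq C_pe^{-pj}$ for
every $p$. Ignoring the indices for which $m_{ij}=0$, we deduce that
\begin{equation}\label{eq:small}
\sup_j\frac{2+j}{\log(1/m_{ij})}\longrightarrow0\qquad\text{as }i\to\infty,
\end{equation}
uniformly over the solutions considered.

Let $\gamma(y)=\frac12y+\frac14\log(1+e^y)$, and put
$u_j=\gamma(\vp+j)-\gamma(j)$. Since $\frac12<\gamma'<\frac34$ and $\gamma''>0$, we
have $u_j\in\cH$ and $\vp\leq u_j\leq0$. On the support of $h_{ij}$,
\[
\omega_{u_j}\geq\tfrac12\omega+C^{-1}i\partial\vp\wedge\bar\partial\vp,
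\qquad\text{so}\qquad|\nabla h_{ij}|^2_{\omega_{u_j}}\leq C(1+x).
\]
Apply Proposition~\ref{prop:FK} with $u=u_j$ and $b=j+1$. Given $\delta>0$, first
choose $S$ large, and then use \eqref{eq:small}. This gives $i_0=i_0(\delta)$ such
that
\[
m_{ij}\leq\delta\int_{\operatorname{supp}h_{ij}}(1+x)\,\omega_0^n
\qquad\text{for all }i\geq i_0,\ j\geq0 .
\]

By \eqref{eq:ell}, on the support of $h_{ij}$ the density $d\nu/\omega_0^n$ is
within a uniform factor of the constant $e^{(a+2)i-(2k+\lambda)j}$. These supports
have bounded overlap. Multiply by this constant, sum over $i$ and $j$, and use
Lemma~\ref{lem:integral}. We obtain
\[
\nu(\{\ell\geq i_0\})\leq C\delta\int(1+x)\,d\nu\leq C\delta(Z+1),
\]
with $C$ independent of $\delta$. Also $\nu(\{\ell<i_0\})\leq e^{ai_0}V$. Taking
$C\delta\leq\frac12$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:est}]
Write $F=F_\vp$. Since $\vp\leq0$, Lemma~\ref{lem:Z} and \eqref{eq:ell} give
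\begin{equation}\label{eq:Lp}
\int e^{aF/2}\omega^n\leq C .
\end{equation}
By (P5), $\vp$ is bounded. Hence $f=F+O(1)$ and $\ell=F/2+O(1)$.

Since $s>0$, we have $\Delta(f+C_1\vp)\leq C_1n-\tr\omega_0$ for a large constant
$C_1$. At a minimum of $f+C_1\vp$ we get $\tr\omega_0\leq C_1n$, and so $F\geq-C$
there. It follows that $F\geq-C$ everywhere, and therefore $e^\ell\varrho\leq C$.

Let $U=e^\ell W$ and $M=\max U$. Suppose that $M\geq1$, and put $v=U/M$. By
Lemma~\ref{lem:bochner}, $\Delta v\geq-C$. We bound the mean
$\bar v=V^{-1}\int v\,\omega^n$ from below by an auxiliary Monge--Amp\`ere equation,
as in \cite{CC,GPSS}. Let $p=1+a/4$. By \cite{Yau}, we can solve
\[
\omega_\psi^n=c_1\big(1+\bar v^{-1/2p}v\big)\omega^n,\qquad\sup\psi=0,
\]
where the normalizing constant $c_1$ lies in $[\frac12,1]$. By Cauchy--Schwarz and
\eqref{eq:Lp},
\[
\int\big(\bar v^{-1/2p}ve^F\big)^p\omega_0^n
\leq\bar v^{-1/2}\Big(\int v\,\omega^n\Big)^{1/2}
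\Big(\int e^{aF/2}\omega^n\Big)^{1/2}\leq C .
\]
So $\psi$ is bounded, by (P5). Choose a uniform $\eta>0$ with
$\eta\operatorname{osc}(\psi-\vp)\leq\frac12$. At a maximum of $v+\eta(\psi-\vp)$
we have $v\geq\frac12$ and $\tr\omega_\psi\leq n+C/\eta$. The arithmetic-geometric
mean inequality then gives $\bar v\geq1/C$. On the other hand,
Lemmas~\ref{lem:integral} and \ref{lem:Z} give
\[
V\bar v\leq\int v^a\omega^n\leq M^{-a}\int(1+W)\,d\nu\leq CM^{-a}.
\]
Hence $U\leq C$.

Since $\ell\geq-C$, the functions $x$, $t$ and $s$ are bounded. Moreover,
$t\geq C^{-1}e^{-F/n}$, so $U\geq C^{-1}e^{(1/2-1/n)F}$. As $n\geq3$, this bounds
$F$ from above. It follows that $C^{-1}\omega_0\leq\omega\leq C\omega_0$. Then $\vp$
and $\ell$ are uniformly Lipschitz, and so is $F$.

A Monge--Amp\`ere solution with bounded Laplacian and H\"older positive density
satisfies a $C^{2,\alpha}$ estimate \cite{Wa}. So $\vp$ is bounded in
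$C^{2,\alpha}$. The equation $\Delta f=\tr\rho_0-s$ bounds $f$ in $W^{2,p'}$ for
every finite $p'$. Then \eqref{eq:q} bounds $s$ in $W^{2,p'}$, and hence in
$C^{1,\alpha}$. Thus $f$ is bounded in $C^{2,\alpha}$ and $\vp$ in $C^{4,\alpha}$.
Schauder estimates for these three equations now bound all derivatives.
\end{proof}

\begin{lemma}\label{lem:pos}
A smooth limit of $\lambda_j$-solutions, with $\lambda_j\to\lambda$, is a
$\lambda$-solution.
\end{lemma}

\begin{proof}
The limit has $s\geq0$, and \eqref{eq:T} gives $2\Delta s\leq(s+2\lambda)s$. Since
$s$ has average $\us>0$, the strong maximum principle gives $s>0$.
\end{proof}

Theorem~\ref{th:compact} follows from Theorem~\ref{th:est} and Lemma~\ref{lem:pos}.

\section{Existence of GK metrics}

We now assume that $\cK$ is coercive, and complete the proof of
Theorem~\ref{th:main}.

\subsection{The continuity method}

As in \cite{Ha}, we choose the twisting data so that one solution is known. Let
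$\omega_*$ be any K\"ahler form in the class. Let $\rho_*$ be the
$\omega_*$-harmonic representative of $2\pi c_1(X)$, whose trace is $\us$. For
$\Lambda$ large, the forms
\[
\omega_0=\omega_*+\frac{\Ric(\omega_*)-\rho_*}{\Lambda},\qquad
\mu=\Big(1+\frac{Q_{\omega_*}(\rho_*,\rho_*)}{2\Lambda\us}\Big)\omega_*^n
\]
are positive. By \eqref{eq:top}, $\mu$ has mass $V$. We take these as our reference
data, which does not affect coercivity. At $\omega_*$, with $\lambda=\Lambda$, we
have $\rho_f=\rho_*$. So $\omega_*$ is a $\Lambda$-solution, by \eqref{eq:T}.

\begin{lemma}\label{lem:open}
The set of $\lambda\in(0,\Lambda]$ for which a $\lambda$-solution exists is open.
\end{lemma}

\begin{proof}
Consider the map $\vp\mapsto\bT_\lambda(\vp)\omega_\vp^n$, from $C^{6,\alpha}$
potentials modulo constants to $C^{0,\alpha}$ top-degree forms of integral zero.
For $\lambda>0$, Lemma~\ref{lem:hess} shows that its derivative at a
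$\lambda$-solution is invertible. Apply the implicit function theorem and elliptic
regularity, and note that $s>0$ is an open condition.
\end{proof}

\subsection{Closedness and conclusion}

Coercivity controls a solution only modulo $G$. The next lemma shows that the
twisting prevents the solutions from drifting along an orbit.

\begin{lemma}\label{lem:I}
There is a constant $A$ such that $I(\vp)\leq A$ for every $\lambda$-solution $\vp$
with $0<\lambda\leq\Lambda$.
\end{lemma}

\begin{proof}
Let $f=f_\lambda(\vp)$. By Corollary~\ref{cor:min}, $\cK(\vp,f)\leq\cK(0,0)=0$. The
pair $(\vp,f+\Lambda C_0)$ is admissible. By coercivity and \eqref{eq:quad}, there
is $g\in G$ such that $g^*\omega_\vp=\omega_\psi$ with $I(\psi)\leq C$.

Write $g^*\omega_0=\omega_u$. Normalize $\sup\psi=\sup u=0$ and $g^*\vp=\psi-u$.
The pull-back of the pair $(\vp,f)$ is $(\psi,f')$, where
\[
f'=f_\lambda(\psi)+\lambda w,\qquad w=u+\bar\vp-\bar\psi .
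\]
By monotonicity of $\cE$ and (P1),
\[
\bar\vp+C_0\geq\sup(\psi-u)\geq V^{-1}\big(\cE(\psi)-\cE(u)\big)\geq c_2I(u)-C,
\]
for a fixed $c_2>0$. Hence
\begin{equation}\label{eq:w}
w\geq u+c_2I(u)-C .
\end{equation}

From now on, norms are taken with respect to $\omega_\psi$. By \eqref{eq:w}, (P2)
and the non-negativity of entropy, $\int f'\omega_\psi^n\geq\lambda I(u)/C-C$.
Since $\cK$ is $G$-invariant, $\cK(\psi,f')=\cK(\vp,f)\leq0$. Lemma~\ref{lem:lower}
therefore gives
\begin{equation}\label{eq:f'}
\|\nabla f'\|_{L^2}^2+\lambda I(u)\leq C .
\end{equation}

Let $s'=g^*s=\tr\rho_0-\Delta f'$, which is positive. By Corollary~\ref{cor:min},
$\cK(\psi,f')\leq\cK(\psi,f'-\lambda w)$. By \eqref{eq:quad}, (P2) and
\eqref{eq:f'}, this implies
\[
2\int ws'\,\omega_\psi^n\leq\lambda\|\nabla u\|_{L^2}^2\leq C\lambda(1+I(u))\leq C .
\]
Using (P2) and \eqref{eq:f'} again,
\[
\int(-u)s'\,\omega_\psi^n\leq C\int(-u)\,\omega_0\wedge\omega_\psi^{n-1}
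+\|\nabla u\|_{L^2}\|\nabla f'\|_{L^2}\leq C(1+I(u))^{1/2}.
\]
Together with \eqref{eq:w}, these two bounds give
$c_2\us V\,I(u)\leq C(1+I(u))^{1/2}$. So $I(u)\leq C$. Finally,
$I(\vp)=I(\psi,u)\leq C$, by (P2).
\end{proof}

\begin{proof}[Proof of existence in Theorem~\ref{th:main}]
The set of $\lambda\in(0,\Lambda]$ admitting a $\lambda$-solution contains
$\Lambda$, and it is open by Lemma~\ref{lem:open}. It is closed by
Lemma~\ref{lem:I}, Theorem~\ref{th:est} and Lemma~\ref{lem:pos}. So it is the whole
interval. The estimates are uniform in $\lambda$, so a sequence of
$\lambda$-solutions with $\lambda\to0$ converges smoothly. By Lemma~\ref{lem:pos},
the limit is a GK metric.
\end{proof}

\end{document}
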